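\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Hypergeometric series with irrational parameters]{Algebraic independence measures for hypergeometric series with irrational parameters}
\author{Claude}
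\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi_1,\dots,\xi_n$ be values at algebraic points of entire hypergeometric series, with any number of summation indices and with algebraic parameters that may be irrational. We bound the nonzero values of integer polynomials at $(\xi_1,\dots,\xi_n)$ from below by a power of the height. The growth of the exponent with the degree is optimal up to a logarithmic factor. In particular, no $\xi_i$ is a Liouville number or a $U$-number.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Qb$ be the field of algebraic numbers in $\bC$. The \emph{height} of a polynomial with integer coefficients is the largest absolute value of these coefficients. A series $\sum a_nz^n/n!\in\Qb[[z]]$ is an \emph{$E$-function} when it satisfies a linear differential equation over $\Qb(z)$ and, for some $C$, the conjugates of $a_0,\dots,a_n$ and their least common denominator are at most $C^{n+1}$. The basic examples, given by Siegel in 1929 \cite{Si}, are the series
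\begin{equation}\label{pFq}
\sum_{n\ge0}\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_q)_n\,n!}\,z^{(q+1-p)n}\qquad(p\le q)
\end{equation}
with \emph{rational} parameters. The Siegel--Shidlovskii theorem \cite{Sh} computes the transcendence degree of the values of a system of $E$-functions. In 1962, Lang \cite{La} made it quantitative for algebraically independent functions: a nonzero integer polynomial of fixed degree and large height $H$ is, at these values, at least a fixed power of $1/H$ in modulus. In 2006, Beukers \cite{Be} determined all relations between the values by means of Andr\'e's theory of $E$-operators \cite{An}. More recently, Fischler and Rivoal \cite{FR} proved that no value of an $E$-function at an algebraic point is a Liouville number, and Adamczewski and Faverjon \cite{AF2} obtained measures of Lang's type with no independence hypothesis; see also \cite{AF3}.

Extending these measures to irrational algebraic parameters is an old problem. Galochkin showed in 1981 \cite{G2} that \eqref{pFq} is an $E$-function only if its irrational parameters cancel in pairs modulo $\bZ$. Otherwise the denominators grow too fast for Siegel's construction. The work of Osgood \cite{Os}, Galochkin \cite{G1} and their successors (see \cite{FN}) bounds linear forms in the values of particular series \eqref{pFq}, under restrictions on the parameters and on the field of coefficients. It does not reach polynomials of arbitrary degree.

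Here we obtain such measures for all algebraic parameters and all algebraic points (Theorem \ref{main}). The result covers series with several summation indices, and it allows the coefficients of an arbitrary $G$-function as an extra factor. For instance, $\xi=\sum_{n\ge0}1/(\sqrt2)_n$ satisfies
\[
|Q(\xi)|\ge c(\delta)\,H^{-C\delta\log\delta}
\]
for every nonzero $Q\in\bZ[X]$ of degree at most $\delta$ and height at most $H$, where $\delta\ge2$. The proof also shows which polynomials vanish (Theorem \ref{lift}). Besides \eqref{pFq}, the class treated contains Humbert's confluent series $\Phi_2$, Mellin transforms of $E$-functions at irrational exponents, and solutions of Laplace's differential equation of any order.

The method is to replace the irrational parameters by variables $\lambda$. At integer points $\lambda$ the denominators are only exponential, so an auxiliary polynomial of degree $L$ can be found with coefficients $e^{O(L)}$ in the basis of binomial coefficients. Relative to that basis, an irrational algebraic point has denominators of order $L^{cL}$. This gap gives a zero estimate, in which contiguity relations take the place of derivatives with respect to $\lambda$.

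Several devices are borrowed. We adjoin the coefficients of a relation as new variables, as in Chudnovsky's graded Pad\'e approximations \cite{Ch} and in Adamczewski and Faverjon's proof of Nishioka's theorem \cite{AF1}. The division by a power of the relation is taken from the latter. Our use of a field of sequences of small height follows Vojta's treatment of moving targets \cite{Vo}. The geometric part of the zero estimate is the argument of Masser--W\"ustholz \cite{MW} and Philippon \cite{Ph}, and its elimination step uses Canny's perturbation \cite{Ca}.

The plan is the following. Section 2 defines our series. Section 3 states the theorems, deforms the series in their parameters, and draws two consequences. Section 4 proves the arithmetic zero estimate, and Section 5 carries it over to forms evaluated along solutions of a differential-difference system. The theorems are proved in Section 6.

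\section{Notations and preliminaries}

\subsection{Horn series}
We write $\bN=\{0,1,\dots\}$, $|k|=\sum|k_i|$ and $k!=\prod k_i!$. For $m\ge0$ we put
\[
(\gamma)_m=\gamma(\gamma+1)\cdots(\gamma+m-1),\qquad(\gamma)_{-m}=\frac1{(\gamma-1)\cdots(\gamma-m)}.
\]
A formal series is \emph{D-finite} if its partial derivatives span a finite-dimensional space over the field of rational functions. A \emph{$G$-array} is a family $(u_k)_{k\in\bN^l}$ in a number field such that $\sum u_kv^k$ is D-finite and, for some $C$, the conjugates and the least common denominator of the $u_k$ with $|k|\le n$ are at most $C^{n+1}$.

By a \emph{Horn series} we mean a series
\begin{equation}\label{horn}
f(z)=\sum_{k\in\bN^l}u_k\,\frac{(\gamma_1)_{m_1(k)}\cdots(\gamma_q)_{m_q(k)}}{k!}\,z^{w(k)},\qquad w(k)=\sum_ik_i-\sum_im_i(k).
\end{equation}
Here $(u_k)$ is a $G$-array, the $m_i$ are linear forms with integer coefficients, and all coefficients of $w$ are required to be positive. The \emph{parameters} $\gamma_i$ are algebraic numbers, and $\gamma_i$ is not a positive integer when $m_i$ has a negative coefficient. Let $\cH$ be the $\Qb[z]$-algebra generated by the Horn series. Its elements are entire (Lemma \ref{deform}), and it is stable under $z\mapsto\alpha z$ for $\alpha\in\Qb$.

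The case $l=1$, $q=0$ gives all $E$-functions. Since $1/(b)_n=(-1)^n(1-b)_{-n}$, every series \eqref{pFq} with algebraic parameters lies in $\cH$. Since $\gamma/(n+\gamma)=(\gamma)_n/(\gamma+1)_n$, so does $\int_0^1t^{\gamma-1}f(tz)\,dt$ for every $E$-function $f$ and every algebraic $\gamma$ with positive real part.

\subsection{The size of a polynomial}\label{size}
Let $K\subset\bC$ be a number field and let $\lambda=(\lambda_1,\dots,\lambda_r)$ be variables, with $r\ge1$. We write $\partial=d/dz$. Let $\Lambda$ be the $\mathcal O_K$-module with \emph{standard basis}
\[
\binom{\lambda_1}{a_1}\cdots\binom{\lambda_r}{a_r}\frac{z^{a_0}}{a_0!}\qquad(a_0,\dots,a_r\in\bN).
\]
An element of $\Lambda$ has \emph{size at most $L$} if its total degree is at most $L$ and all conjugates of its coordinates in this basis are at most $e^L$ in modulus.

A polynomial $P\in K[\lambda,z]$ belongs to $\Lambda$ exactly when $\partial^aP(j,0)\in\mathcal O_K$ for all $a\in\bN$ and $j\in\bZ^r$. So $\Lambda$ is a ring. The coordinates of $P$ are iterated finite differences of these numbers, and $|\binom xa|\le2^{|x|+a}$ for $x\in\bC$. It follows that the property of having size $O(L)$ is preserved by sums and products of boundedly many terms, by $\partial^a$, by translations $\lambda\mapsto\lambda+j$ with $j\in\bZ^r$ and $|j|=O(L)$, and by any fixed substitution in $\GL_r(\bZ)$.

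\subsection{Admissible series}
Fix $\zeta\in K^r$ such that $1,\zeta_1,\dots,\zeta_r$ are linearly independent over $\bQ$. A series $G(\lambda;z)=\sum a_n(\lambda)z^n/n!$ with $a_n\in K(\lambda)$ is \emph{admissible} if the following conditions hold for some $C$.
\begin{itemize}
\item[(A1)] For every $j\in\bZ^r$, each $a_n$ is regular at $\zeta+j$ and $|a_n(\zeta+j)|\le C^{n+|j|+1}$.
\item[(A2)] For every $n$ there is a nonzero $D_n\in K[\lambda]$ such that $D_n$ and $D_na_0,\dots,D_na_n$ lie in $\Lambda$ and have size at most $C(n+1)$.
\item[(A3)] The series $\partial^aG(\lambda+j;z)$, for $a\in\bN$ and $j\in\bZ^r$, span a finite-dimensional space over $K(\lambda,z)$.
\end{itemize}
By \S\ref{size}, the admissible series form a $K[\lambda,z]$-algebra which is stable under $\partial$ and under integer translations of $\lambda$. The notion is unchanged when a substitution in $\GL_r(\bZ)$ is applied to both $\lambda$ and $\zeta$. We denote by $\cF\subset K(\lambda)((z))$ the fraction field of this algebra.

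From now on, $\ord$ without a subscript is the order at $z=1$, and $\cD$ is the ring of D-finite series in $K((z-1))$.

\section{The main theorem}
Since $\cH$ is stable under $z\mapsto\alpha z$, values at arbitrary algebraic points are also values at $1$.

\begin{theorem}\label{main}
Let $f_1,\dots,f_n\in\cH$, let $\xi=(f_1(1),\dots,f_n(1))$, and let $\tau$ be the transcendence degree of $\bQ(\xi)$. Let $r\ge1$ be an integer such that $1$ and the parameters occurring in the $f_i$ span a $\bQ$-vector space of dimension at most $r+1$. Then there are a constant $C$ and, for each $\delta\ge2$, a constant $c(\delta)>0$ with the following property. If $Q\in\bZ[X_1,\dots,X_n]$ has degree at most $\delta$ and height at most $H$, and if $Q(\xi)\ne0$, then
\[
|Q(\xi)|\ge c(\delta)\,H^{-CN(\log\delta)^r},
\]
where $N$ is the smaller of $\delta^\tau$ and the number of monomials of $Q$.
\end{theorem}

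For $\tau\ge1$, the pigeonhole principle shows that an exponent of order $\delta^\tau$ is necessary. We do not know whether the factor $(\log\delta)^r$ can be removed, and our proof does not make $c(\delta)$ effective. The next statement describes the case $Q(\xi)=0$.

\begin{theorem}\label{lift}
Let $f$ be a column of $n$ elements of $\cH$ with $f'=A_0f$, where $A_0$ has entries in $\Qb(z)$. Let $\alpha\ne0$ be an algebraic number which is not a pole of $A_0$. If $Q\in\Qb[X_1,\dots,X_n]$ is homogeneous and $Q(f(\alpha))=0$, then $Q=\widetilde Q(\alpha,X)$ for some $\widetilde Q\in\Qb[z,X]$, homogeneous in $X$, with $\widetilde Q(z,f(z))=0$.
\end{theorem}

Both proofs are given in Section 6. The next paragraph supplies the families on which they operate.

\subsection{Preliminary results}

\begin{lemma}\label{spec}
Let $\phi$ be a homomorphism from a domain $\mathcal O$ to a field $E$. If finitely many series in $\mathcal O[[z]]$ are linearly dependent over $\mathcal O[z]$, then their images under $\phi$ are linearly dependent over $E[z]$.
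\end{lemma}
\begin{proof}
A relation of degree at most $e$ between series $G_i$ exists if and only if all maximal minors of the matrix of coefficients of the $z^aG_i$, $0\le a\le e$, vanish. This condition is preserved by $\phi$.
\end{proof}

Given finitely many parameters, and $r$ as in Theorem \ref{main}, we can choose $\zeta\in\Qb^r$ such that $1,\zeta_1,\dots,\zeta_r$ are linearly independent over $\bQ$ and each parameter lies in $\bQ+\sum\bZ\zeta_i$. Let $K$ be any number field containing all the algebraic numbers involved.

\begin{lemma}\label{deform}
With these choices, the series \eqref{horn} equals $G(\zeta;z)$ for an admissible series $G$.
\end{lemma}
\begin{proof}
Write $\gamma_i=\ell_i(\zeta)$, where $\ell_i$ is an affine form with integer linear part and rational constant term. If $\ell_i$ is not constant, then $\ell_i(\zeta+j)$ is irrational for all $j\in\bZ^r$. Define $G$ by replacing $\gamma_i$ with $\ell_i(\lambda)$ in \eqref{horn}. For $m\ge0$ put $\{x\}_m=\binom{x+m-1}m$ and $\{x\}_{-m}=\binom{x-1}m^{-1}$. Then
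\[
a_n=\sum_{w(k)=n}u_kc_k\prod_i\{\ell_i(\lambda)\}_{m_i(k)},\qquad c_k=\frac{n!\prod_{m_i(k)\ge0}m_i(k)!}{k!\prod_{m_i(k)<0}|m_i(k)|!}.
\]
All the integers occurring here are at most $n'$ in modulus, for some integer $n'=O(n+1)$. Let $d$ be the least common multiple of $1,\dots,n'$. Then $d=e^{O(n')}$, and $\binom ab$ divides $d$ whenever $0\le b\le a\le n'$. By the definition of $w$, the number $c_k$ is a quotient of two multinomial coefficients. Hence $c_k=e^{O(n')}$, and a fixed power of $d$ clears its denominator.

We have
\[
d\binom{x-1}{n'}\{x\}_{-m}=d\binom{n'}m^{-1}\binom{x-1-m}{n'-m}\qquad(0\le m\le n').
\]
If $d_0$ is a denominator of $\ell_i(0)$, then $d_0^{2n'}\binom{\ell_i(\lambda)+a}b$ is integer-valued and has size $O(n')$, for integers $|a|\le n'+1$ and $0\le b\le n'$. So (A2) holds with $D_n$ equal to an integer $e^{O(n')}$ times the product of the $\binom{\ell_i(\lambda)-1}{n'}$, taken over those $i$ for which $m_i$ has a negative coefficient. These factors are nonzero by the hypothesis on $\gamma_i$.

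For such an $i$ and $x=\ell_i(\zeta+j)$, the $b$-th smallest of the numbers $|x-1|,\dots,|x-m|$ is at least $cb$, with $c>0$ independent of $j$. Thus $|\{x\}_{-m}|\le c^{-m}$, and (A1) follows.

For (A3), take new variables $x=(x_1,\dots,x_q)$ and $v=(v_1,\dots,v_l)$, and put
\[
\Phi(x;v)=\sum_ku_k\,(x_1)_{m_1(k)}\cdots(x_q)_{m_q(k)}\frac{v^k}{k!}.
\]
The generating series of a proper hypergeometric term is D-finite \cite{WZ,AP}, and so is the Hadamard product of two D-finite series \cite{Li}. Hence the derivatives of $\Phi$ with respect to $v$ span a space $\mathcal V$ of finite dimension $n_0$ over $K(x,v)$.

Let $\vartheta=(v_i\,\partial/\partial v_i)_i$ and let $e_i$ denote the unit vectors. We have
\[
x_i\Phi(x+e_i;v)=(x_i+m_i(\vartheta))\Phi.
\]
So translation by $e_i$ maps $\mathcal V$ into itself, and onto itself by dimension. Therefore any $n_0+1$ of the series $w(\vartheta)^a\Phi(x+j;v)$ are linearly dependent over $K[x,v]$. Replace $v_i$ by $v_iz^{w(e_i)}$, and apply Lemma \ref{spec} to the specialization $x_i=\ell_i(\lambda)$, $v_i=1$. We find that any $n_0+1$ of the series $(z\partial)^aG(\lambda+j;z)$ are linearly dependent over $K(\lambda,z)$.
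\end{proof}

\begin{lemma}\label{basis}
Let $G_1,\dots,G_n$ be admissible. After a substitution in $\GL_r(\bZ)$, there is a column $F={}^T(F_1,\dots,F_m)$ of admissible series with the following properties.
\begin{itemize}
\item[(1)] The $F_k$ are linearly independent over $K(\lambda,z)$, and their span contains $1,G_1,\dots,G_n$.
\item[(2)] We have $\partial F=AF$ and $F(\lambda;z)=B_iF(\lambda+e_i;z)$ for $1\le i\le r$, with matrices $A$, $B_i$ over $K(\lambda,z)$, the $B_i$ being invertible.
\item[(3)] The matrices $A$ and $B_i^{\pm1}$ have a common denominator $\Omega\in K[\lambda,z]$ such that $\Omega(\zeta+j,z)$ is a nonzero polynomial for all $j\in\bN^r$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $F$ among the translates of the derivatives of $1,G_1,\dots,G_n$, as a basis of their span. This gives (1) and (2).

Let $\Omega$ be any common denominator. Let $\Omega^{\mathrm{top}}(\lambda)$ be the homogeneous part of highest degree of its leading coefficient with respect to $z$. Every nonempty open cone in $\mathbb R^r$ contains a basis of $\bZ^r$. So after a substitution we may suppose that $\Omega^{\mathrm{top}}$ has no zero on $\mathbb R_{\ge0}^r\setminus\{0\}$. A product of translates of $\Omega$ is a common denominator for the new matrices. Its leading coefficient does not vanish at $\zeta+j$ when $j\in\bN^r$ and $|j|$ is large. It remains to replace $F(\lambda;z)$ by $F(\lambda+j_0;z)$ for a large $j_0\in\bN^r$.
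\end{proof}

\begin{lemma}\label{regular}
The field $K(\lambda,z)$ is algebraically closed in $\cF$. Hence $R\otimes_{K(\lambda,z)}\cF$ is a domain for every domain $R$ containing $K(\lambda,z)$.
\end{lemma}
\begin{proof}
It suffices to treat an element $\phi=G_1/G_2$ of $\cF$ which is integral over $K[\lambda,z]$. Suppose that the first nonzero coefficient of $G_2$ does not vanish at $\zeta+j$. Then $\phi(\zeta+j;z)$ is meromorphic on $\bC$ by (A1), and integral over $\bC[z]$. It is thus a polynomial, of degree bounded independently of $j$. These points $\zeta+j$ are Zariski dense, so $\phi\in K(\lambda)[z]$. The second assertion is the usual property of regular extensions in characteristic zero.
\end{proof}

\subsection{Two consequences}
Recall that Mahler's exponent $w_\delta(\xi)$ is the supremum of the numbers $w$ such that infinitely many $Q\in\bZ[X]$ of degree at most $\delta$ satisfy $0<|Q(\xi)|<H(Q)^{-w}$.

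\begin{corollary}
If $\xi$ is a quotient of two values of elements of $\cH$ at algebraic points, then $w_\delta(\xi)=O(\delta(\log\delta)^r)$, with $r$ as in Theorem \ref{main}. In particular, $\xi$ is neither a Liouville number nor a $U$-number.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to $X_2^\delta Q(X_1/X_2)$, which has at most $\delta+1$ monomials.
\end{proof}

The series $f=\sum z^n/(\gamma)_n$ is not rational and satisfies $zf'=(z-\gamma+1)f+\gamma-1$. Theorem \ref{lift}, applied to $(1,f)$, shows that $f(1)$ is transcendental. With Theorem \ref{main}, this gives the example in the introduction. The next family of examples goes beyond \eqref{pFq}.

\begin{corollary}
Let $x_1,\dots,x_l$ be distinct algebraic numbers, and let $b_1,\dots,b_l$ be algebraic numbers such that no $b_i$ is an integer and $b=\sum b_i$ is not an integer. Put $P=\prod(x-x_i)$ and $P_1=P\sum b_i/(x-x_i)$. Let $y\in\Qb[[z]]$ be a nonzero solution of Laplace's equation
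\[
zP(\partial)y+P_1(\partial)y=0.
\]
Then $y$ and its derivatives lie in $\cH$. For every algebraic $\alpha\ne0$, the numbers $1,y(\alpha),\dots,y^{(l-1)}(\alpha)$ are linearly independent over $\Qb$.
\end{corollary}
\begin{proof}
Write $y=\sum a_nz^n/n!$ and let $g=\sum a_nx^{-n-1}$ be its Laplace transform. Then $h=Pg$ satisfies $h'-(P_1/P)h=P_2$, for a polynomial $P_2$ of degree at most $l-2$. Put $\phi=\prod(x-x_i)^{b_i}$. Since $b\notin\bZ$, we have $h=\phi\int P_2/\phi$, the integration being termwise at infinity. So $y$ is a $\Qb$-linear combination, over $0\le a\le l-2$, of the series
\[
\sum_{k,k'\in\bN^l}\ \prod_i\frac{(1-b_i)_{k_i}(b_i)_{k'_i}x_i^{k_i+k'_i}}{k_i!\,k_i'!}\cdot\frac1{a+1-b-|k'|}\cdot\frac{z^{|k|+|k'|+l-2-a}}{(|k|+|k'|+l-2-a)!}.
\]
Each of them is a monomial times a Horn series. To see that $\cH$ is stable under $\partial$, differentiate \eqref{horn}, write $w(k)=\sum k_iw(e_i)$, and replace $k$ by $k+e_i$ in the $i$-th part. Each part becomes a monomial times a Horn series, since $(\gamma)_{m+m'}=(\gamma)_{m'}(\gamma+m')_m$. (A parameter which is an integer can first be absorbed into the $G$-array if necessary; in the present case the only integer parameter is attached to the form $-|k|-|k'|$, and it stays nonpositive.)

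By Theorem \ref{lift}, it remains to see that $1,y,\dots,y^{(l-1)}$ are linearly independent over $\bC(z)$. A relation would give $\mathcal Lg\in\bC[x,1/x]$ for a nonzero differential operator $\mathcal L$ whose coefficients are polynomials of degree less than $l$. Two branches of $g$ differ by a multiple of $\phi/P$. That function has $l$ finite branch points, so $\mathcal L$ cannot annihilate it. Hence $g$ is single-valued, and therefore rational. As $b_i\notin\bZ$, the equation for $h$ forces $h(x_i)=0$ for all $i$. Then $g$ is a polynomial, and so $g=0$, a contradiction.
\end{proof}

\section{Zeros of polynomials of small size}

\subsection{One variable}

\begin{lemma}\label{one}
Let $c>0$ and let $\gamma$ be an irrational algebraic number. Let $D$ be a large integer and $N\ge1$. Let $Q\in\bQ[x]$ be a nonzero $\bZ$-linear combination of products of at most $N$ of the polynomials $p_0,\dots,p_D$. Suppose that the absolute values of the coefficients of this combination add up to at most $e^{cDN}$.
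\begin{itemize}
\item[(1)] If $p_a=x^a/a!$, then $\ord_1Q=O(DN/\log D)$.
\item[(2)] If $p_a=\binom xa$, then $\sum_{j\in\bZ}\ord_{\gamma+j}Q=O(DN/\log D)$.
\end{itemize}
The implied constants depend only on $c$ and $\gamma$.
\end{lemma}
\begin{proof}
Write $Q=\sum q_kx^k$, and let $\mu$ be the quantity to be bounded. In both cases $\deg Q\le DN$, we have $|Q|\le e^{(c+2)DN}$ on the circle $|x|=D$, and only primes $p\le D$ divide the denominators of the $q_k$. We shall use $v_p(k!)\le k/(p-1)$ and
\[
\sum_{p\le D}\frac{\log p}{p-1}=\log D+O(1).
\]

(1) Let $q_k$ be the first nonzero coefficient. Since $k!\,q_k\in\bZ$, we get $|q_k|D^k\ge e^{-O(DN)}$. Jensen's formula gives $|q_k|D^kD^\mu\le e^{(c+2)DN}$.

(2) Let $k=\deg Q$. Since $Q$ is integer-valued, $k!\,q_k\in\bZ$. Let $\varphi\in\bZ[x]$ be the minimal polynomial of $\gamma$. Let $\mathcal P$ be the set of primes which do not divide its leading coefficient and modulo which it has no root. A transitive permutation group of degree at least two contains an element without fixed points. So $\mathcal P$ has positive density, by Chebotarev's theorem.

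Write $Q=Q_1\prod_j\varphi(x-j)^{\mu_j}$ with $\sum\mu_j=\mu$. For $p\in\mathcal P$, the polynomial $Q_1$ takes $p$-integral values on $\bZ$ and has degree at most $k-\mu$. Hence $v_p(q_k)\ge-(k-\mu)/(p-1)$ for these $p$. It follows that $|q_k|D^k\ge e^{-O(DN)}D^{c'\mu}$, with $c'>0$ depending only on $\gamma$. Cauchy's inequality gives $|q_k|D^k\le e^{(c+2)DN}$.
\end{proof}

\subsection{Several variables}

\begin{proposition}\label{zero}
Let $c,\epsilon>0$ and let $L$ be large enough. For every nonzero $\Delta\in\Lambda$ of size at most $cL$, there is $j\in\bN^r$ with $|j|\le\epsilon L$ and $\ord\Delta(\zeta+j,z)\le\epsilon L$.
\end{proposition}
\begin{proof}
Suppose that there is no such $j$. After taking the norm, we may assume that $\Delta$ has rational coefficients and size $O(L)$. Put $\rho=r+1$ and
\[
S=\lfloor\epsilon L/\rho^2\rfloor,\qquad D=\max(\deg\Delta,S+1),\qquad\Sigma_k=\bZ^r\cap[0,kS]^r.
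\]
Thus $D=O(S)$. We regard $\bZ^r$ as a subgroup of the space $\bC^\rho$ with coordinates $(\lambda,z)$.

\smallskip
\emph{Step 1: a persistent component.} For $0\le k\le\rho$, let $U_k$ be the set of polynomials $\partial^a\Delta(\lambda+j,z)$ with $j\in\Sigma_k$ and $a\le kS$. Their common zero set $Z_k\subset\bC^\rho$ contains $\Xi_k=(\zeta+\Sigma_{\rho-k})\times\{1\}$. Let $v_k$ be the largest dimension of a component of $Z_k$ which meets $\Xi_k$. We have $\rho-1\ge v_0\ge\dots\ge v_\rho\ge0$. So $v_k=v_{k+1}=:v$ for some $k$.

Let $V$ be a component of $Z_{k+1}$ of dimension $v$ which meets $\Xi_{k+1}$. For $j\in\Sigma_1$, the translate $V+j$ meets $\Xi_k$, and $\partial^aG$ vanishes on it for all $G\in U_k$ and $a\le S$. In particular, $V+j$ is a component of $Z_k$.

The stabilizer $W$ of $V$ is a linear subspace of $\bC^\rho$. Let $h$ be the rank of $W\cap\bZ^r$. Put $\iota=1$ if $W$ contains the $z$-axis, and $\iota=0$ otherwise. Then $h+\iota\le v$. The number $\Pi$ of distinct translates $V+j$ with $j\in\Sigma_1$ is at least $(S+1)^{r-h}$.

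\smallskip
\emph{Step 2: isolated zeros.} Let $G_1,\dots,G_{\rho-v}$ be generic linear combinations of $U_k$. Let $G_{\rho-v+1},\dots,G_\rho$ be generic linear combinations of the standard basis elements of degree at most $D$. Denote the list of all these generic coefficients by $u$, and the resulting system by $G(u)$.

Each $V+j$ is a component of $G_1=\dots=G_{\rho-v}=0$. The other $v$ equations cut it transversally in at least $D^v$ general points, and these are isolated zeros of $G(u)$.

If $\iota=0$, then $\partial$ is not tangent to $V+j$ at such a point. We can then choose local coordinates $s_1,\dots,s_\rho$ in which $\partial=\partial/\partial s_1$ and $V+j$ is given by $s_1=\dots=s_{\rho-v}=0$. The polynomials $G_1,\dots,G_{\rho-v}$ lie in the ideal $(s_1^{S+1},s_2,\dots,s_{\rho-v})$. So the zero has multiplicity at least $S+1$.

Let $\mu$ be the total multiplicity of all these zeros. By B\'ezout's theorem,
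\begin{equation}\label{bezout}
(S+1)^{\rho+v-h-\iota}\le\Pi\,(S+1)^{1-\iota}D^v\le\mu\le D^\rho.
\end{equation}
For large $L$ this forces $h+\iota=v$. Thus $V$ is a coset of $W$, and $W$ is spanned by $W\cap\bZ^r$ together with, when $\iota=1$, the $z$-axis.

If $\iota=0$, the coordinate $x=z$ equals $1$ at all our zeros.

If $\iota=1$, then $h<r$, and $\Pi\le D^{r-h}$ by \eqref{bezout}. So some coset of $W$ contains $\gg S^h$ points of $\Sigma_1$. These points can be covered by $O((S/B)^h)$ cubes of side $B$. For $h\ge1$ and a large constant $B$, one cube contains more than $(B+1)^{h-1}$ of them. Hence $W\cap\bZ^r$ contains $h$ independent vectors of bounded length. So, also when $h=0$, some primitive integer linear form in $\lambda$ with bounded coefficients is constant on $V$. After one of finitely many substitutions in $\GL_r(\bZ)$, this form is the coordinate $x=\lambda_1$. At all our zeros, $x$ then lies in $\gamma+\bZ$, where $\gamma$ belongs to a fixed finite set. By the hypothesis on $\zeta$, the number $\gamma$ is irrational.

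\smallskip
\emph{Step 3: elimination.} Let $x'_1,\dots,x'_r$ be the coordinates other than $x$. For an arbitrary system $G=(G_1,\dots,G_\rho)$ of polynomials of degree at most $D$, consider the $\bC[x]$-linear map $(E_i)\mapsto\sum E_iG_i$. Here the $E_i$ have degree at most $rD$ in $x'$, and the target consists of the polynomials of degree at most $\rho D$ in $x'$.

In the standard bases, the matrix of this map has $N=O(D^r)$ rows. Each entry is a $\bZ$-linear combination of products of a coordinate of $G$ and a basis polynomial in $x$. The absolute values of the coefficients of this combination add up to $e^{O(D)}$. The map is onto for $G=({x'_1}^D,\dots,{x'_r}^D,1)$. So some $N\times N$ minor $\Phi(G;x)$ is not identically zero. This minor vanishes at the $x$-coordinate of every common zero of $G$.

Let $g$ be a system with generic coordinates, and write
\[
\Phi(G(u)+tg;x)=t^a\Phi_0(u,g;x)+O(t^{a+1}),\qquad\Phi_0\ne0.
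\]
Give $(u,g)$ complex values which are algebraically independent over $\Qb$. For generic $t$, the system $G(u)+tg$ is a generic system of degree $D$. Its zeros are therefore simple and have distinct $x$-coordinates. As $t\to0$, exactly $\nu$ of them tend to any given isolated zero of $G(u)$ of multiplicity $\nu$.

By Hurwitz's theorem, $\Phi_0(u,g;x)$ has at least $\mu$ zeros, counted with multiplicity, at $x=1$ if $\iota=0$, and in $\gamma+\bZ$ if $\iota=1$. These points are algebraic. So the same holds for every nonzero coefficient $Q(x)$ of $\Phi_0$, viewed as a polynomial in $(u,g)$.

Since $N!=e^{O(DN)}$, Lemma \ref{one} applies to $Q$ and gives $\mu=O(D^\rho/\log D)$. This contradicts the inequality $\mu\ge S^\rho$ from \eqref{bezout}.
\end{proof}

\section{Forms vanishing along a family of solutions}\label{forms}
Let $\widetilde A$ and $\widetilde B_1,\dots,\widetilde B_r$ be $N_0\times N_0$ matrices over $K(\lambda,z)$, the $\widetilde B_i$ being invertible. Suppose that $\widetilde A$ and the $\widetilde B_i^{\pm1}$ have a common denominator $\Omega$ with $\Omega(\zeta+j,z)\ne0$ for all $j\in\bN^r$. Let $\mathbf y_j\in K((z-1))^{N_0}$, $j\in\bN^r$, be row vectors such that
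\begin{equation}\label{family}
\mathbf y_j'=\mathbf y_j\widetilde A(\zeta+j,z),\qquad\mathbf y_{j+e_i}=\mathbf y_j\widetilde B_i(\zeta+j,z).
\end{equation}

Fix integers $N,\delta\ge1$, and take variables $x=(x_1,\dots,x_N)$ and $y=(y_1,\dots,y_{N_0})$. Let $\cS_k\subset K[x,y]$ be the space of polynomials which are homogeneous of degree $k$ in $x$ and of degree $\delta k$ in $y$. The algebra $\cS=\bigoplus\cS_k$ is generated by $\cS_1$. An element of $\cS_k$ with extended coefficients will be called a \emph{form of degree $k$}. For $\beta\in K^N$ we put
\[
[P]_{\beta,j}=P(\zeta+j,z,\beta,\mathbf y_j)
\]
whenever the coefficients of $P$ can be specialized at $\lambda=\zeta+j$.

On $K(\lambda,z)\otimes\cS_k$ define
\[
\nabla P=\partial P+\sum_\nu(y\widetilde A)_\nu\frac{\partial P}{\partial y_\nu},\qquad\sigma_iP=P(\lambda+e_i,z,x,y\widetilde B_i).
\]
By \eqref{family},
\begin{equation}\label{ops}
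[\nabla P]_{\beta,j}=[P]_{\beta,j}',\qquad[\sigma_iP]_{\beta,j}=[P]_{\beta,j+e_i}.
\end{equation}
A subspace is \emph{stable} if it is preserved by $\nabla$ and the $\sigma_i$. By dimension, it is then preserved by the $\sigma_i^{-1}$. The following is a variant of a lemma of Shidlovskii \cite[Chapter 3]{Sh}.

\begin{lemma}\label{bounded}
Every stable subspace of $K(\lambda,z)\otimes\cS_k$ has a system of Pl\"ucker coordinates consisting of polynomials in $(\lambda,z)$ whose degrees are bounded independently of the subspace.
\end{lemma}
\begin{proof}
A stable subspace defines a stable line in an exterior power. The sum of all stable lines in that exterior power is the direct sum of some of them, generated by $v_1,\dots,v_a$ say. Scale these generators so that $v_i\mapsto v_{i'}$ commutes with the operators whenever the two lines are isomorphic.

The projection of a stable line to each summand is zero or an isomorphism. An endomorphism of a stable line is multiplication by a rational function which is killed by $\partial$ and fixed by the translations, that is, by an element of $K$. So every stable line is generated by a $K$-linear combination of $v_1,\dots,v_a$.
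\end{proof}

\begin{proposition}\label{vanish}
Given $k$ and $c,\eta>0$, there is a constant $C$ such that the following holds for all large $L$. Let $P$ be a form of degree $k$ whose coefficients lie in $\Lambda$ and have size at most $cL$. Let $\beta\in K^N$, and suppose that
\[
\ord[P]_{\beta,j}\ge\eta L\qquad\text{for all }j\in\bN^r\text{ with }|j|\le\eta L.
\]
Then $P$ is a $K(\lambda,z)$-linear combination of at most $\dim\cS_k$ forms $w$ such that
\begin{itemize}
\item[(1)] the coefficients of $w$ are polynomials in $\mathcal O_K[\lambda,z]$ of degree at most $C$, and all conjugates of their coefficients are at most $e^{CL}$ in modulus;
\item[(2)] $[w]_{\beta,j}=0$ for all $j\in\bN^r$.
\end{itemize}
The constant $C$ and the lower bound for $L$ do not depend on $\beta$.
\end{proposition}
\begin{proof}
We may assume that $P\ne0$. Let $\cN$ be the smallest stable subspace containing $P$. It has a basis obtained by applying to $P$ words in $\nabla,\sigma_1,\dots,\sigma_r$ of length less than $\dim\cS_k$. Multiply this basis by a fixed integer and by a fixed product of polynomials $\Omega(\lambda+j,z)$ with $j\in\bN^r$. We get a basis $P_1,\dots,P_\nu$ whose coefficients lie in $\Lambda$ and have size $O(L)$. By \eqref{ops},
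\begin{equation}\label{high}
\ord[P_i]_{\beta,j}\ge\eta L/2\qquad(|j|\le\eta L/2).
\end{equation}

Let $\Delta$ be a nonzero maximal minor of the matrix of coefficients of the $P_i$. Each vector of the corresponding echelon basis of $\cN$ has coordinates $\pm\Delta'/\Delta$ or $0$, where $\Delta'$ is again a maximal minor. All these minors have size $O(L)$. By Lemma \ref{bounded}, such a vector has a nonzero multiple $w$ whose coordinates are polynomials of bounded degree.

Proportionality to the given vector is a linear condition on the boundedly many coefficients of $w$. Written in the standard basis of $\Lambda$, it becomes a system whose coefficients lie in $\mathcal O_K$ and have conjugates $e^{O(L)}$. By Cramer's rule we can therefore choose $w$ to satisfy (1). These forms $w$ span $\cN$, and it remains to prove (2).

Suppose that (2) fails for $w$. The family $([w]_{\beta,j})_j$ lies in a fixed finite-dimensional $K$-space, namely the span of the families obtained from monomials of bounded degree in $\lambda$, $z$ and $y$. Hence there is $j_1\in\bN^r$ with $|j_1|=O(1)$ and $\ord[w]_{\beta,j_1}\le O(1)$.

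Let $0<\epsilon<\eta/2$. Proposition \ref{zero} gives $j\in\bN^r$ with $|j|\le\epsilon L$ and $\ord\Delta(\zeta+j,z)\le\epsilon L$. Apply to $w$ first $|j_1|$ operators $\sigma_i$ and then $|j|$ operators $\sigma_i^{-1}$, so as to obtain $w_1\in\cN$ with $[w_1]_{\beta,j}=[w]_{\beta,j_1}$. The form $w_1$ has a denominator $\Omega_*$ which is a product of $O(1+|j|)$ polynomials $\Omega(\lambda+j',z)$ with $j+j'\in\bN^r$.

Cramer's rule gives $\Delta\Omega_*w_1=\sum q_iP_i$ with $q_i\in K[\lambda,z]$. Evaluate this identity at $j$ and use \eqref{high}. We find
\[
\epsilon L+O(1+\epsilon L)\ge\eta L/2,
\]
with an implied constant independent of $\epsilon$. This is false when $\epsilon$ is small and $L$ is large.
\end{proof}

\section{Proof of the theorems}

\subsection{The basic inequality}
Let $F$ be as in Lemma \ref{basis}. Let $Y$ be a $p\times m$ matrix with entries in $\cD$ such that
\[
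\omega=Y\,F(\zeta;z)
\]
is a constant vector in $\bC^p$.

We first attach to $Y$ a family of the kind studied in Section \ref{forms}. For $j\in\bN^r$ there is a unique matrix over $K(\lambda,z)$ which carries $F(\lambda+j;z)$ to $F(\lambda;z)$. It is a product of translates of the $B_i$. Its specialization $\Gamma_j\in\GL_m(K(z))$ at $\lambda=\zeta$ satisfies
\[
\Gamma_j'=A(\zeta,z)\Gamma_j-\Gamma_jA(\zeta+j,z),\qquad\Gamma_{j+e_i}=\Gamma_jB_i(\zeta+j,z).
\]
Choose a solution $\mathbf b$ of a linear differential system over $K(z)$, with coordinates in $K((z-1))$, such that the entries of $Y$ are among these coordinates. Let $\mathbf y_j$ be the list of all products of a coordinate of $\mathbf b$ and an entry of $\Gamma_j$, and let $N_0$ be its length. Then $(\mathbf y_j)$ satisfies a system \eqref{family}. Moreover $Y\Gamma_j=\mathsf Y(\mathbf y_j)$ for a fixed matrix $\mathsf Y(y)$ of linear forms.

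Let $\mathsf m_1,\dots,\mathsf m_N$ be monomials of degree $\delta\ge1$ in $p$ variables, and put
\[
X=\sum_{\nu=1}^Nx_\nu\,\mathsf m_\nu\big(\mathsf Y(y)F\big)\in\cF\otimes\cS_1,\qquad\theta(\beta)=\sum_{\nu=1}^N\beta_\nu\mathsf m_\nu(\omega).
\]
Then
\begin{equation}\label{Xvalue}
[X]_{\beta,j}=\theta(\beta)\qquad\text{for all }j\in\bN^r.
\end{equation}
Among the monomials of degree $\delta$ in the $F_k$, choose a basis $(E_a)$ of their span over $K(\lambda,z)$. Write $uX=\sum w_aE_a$, where $u\in K[\lambda,z]$ is nonzero and $w_a\in K[\lambda,z]\otimes\cS_1$.

We call $\beta$ \emph{degenerate} if there is a nonzero $u_1\in K[\lambda,z]$ such that $[u_1w_a]_{\beta,j}=0$ for all $a$ and all $j\in\bN^r$. A degenerate $\beta$ has $\theta(\beta)=0$. Indeed, it suffices to use \eqref{Xvalue} at a point $j$ where $(uu_1)(\zeta+j,z)\ne0$.

\begin{proposition}\label{basic}
There is a constant $C_0$, independent of $\delta$ and of the monomials $\mathsf m_\nu$, with the following property. For all large $H$, every nondegenerate $\beta\in\bZ^N$ with $\max|\beta_\nu|\le H$ satisfies
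\[
|\theta(\beta)|>H^{-C_0N(\log2\delta)^r}.
\]
\end{proposition}
\begin{proof}
Choose polynomials $D_n$ and a constant $C_1\ge1$ for which (A2) holds for all the $F_k$ at once. Put $\kappa=5[K:\bQ]+4$. Let $d$ be the least positive integer such that
\begin{equation}\label{d}
d\ge8\kappa\,(r+1)!\,\big(3C_1\kappa\log(3\delta d)\big)^r.
\end{equation}
Then $d=O((\log2\delta)^r)$. Put $\mu=4\kappa d(N+N_0)$. It suffices to show that there is no sequence of nondegenerate $\beta^{(t)}\in\bZ^N$ with
\[
\max_\nu|\beta_\nu^{(t)}|\le H_t,\qquad|\theta(\beta^{(t)})|\le H_t^{-\mu},\qquad H_t\to\infty.
\]
Suppose that there is one.

\smallskip
\emph{Step 1: a prime ideal.} Put $\ell_t=\log H_t/\log\log H_t$. Fix a nonprincipal ultrafilter on the indices $t$; the words ``almost all $t$'' refer to it. Let $\cK$ be the subfield of the ultrapower of $K$ consisting of the classes of sequences whose logarithmic Weil height is $O(\ell_t)$.

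Let $\cI\subset\cK[\lambda,z]\otimes\cS$ be the homogeneous ideal spanned by the forms $w=(w^{(t)})$ such that, for almost all $t$, we have $[w^{(t)}]_{\beta^{(t)},j}=0$ for every $j\in\bN^r$. This ideal is radical, and so is its extension $\cI'$ to $\cK(\lambda,z)\otimes\cS$.

By nondegeneracy, some $w_a$ is not in $\cI'$. So there is a minimal prime $\fP$ of $\cI'$ which does not contain this $w_a$. There is also a form $e\notin\fP$ with $e\fP\subset\cI'$. The quotient $R=(\cK(\lambda,z)\otimes\cS)/\fP$ is a graded domain with $R_1\ne0$. Its Hilbert function $h$ therefore satisfies $h(k)\sim ck^g$, with $c>0$ and $0\le g<N+N_0$.

Fix an integer $b$ so large that $s=2db(N+N_0)$ satisfies
\begin{equation}\label{hilbert}
s\ge\deg e,\qquad h(s-bi)\ge h(s)/2\quad(0\le i\le d).
\end{equation}
Note that $\mu=2\kappa s/b$.

For $k\le s$, let $\cB_k$ be a set of monomials which gives a basis of $R_k$. Let $\pi$ be the projection onto the span of $\cB_k$ with kernel $\fP_k$. Thus $\pi(ww')=\pi(w\,\pi(w'))$ in degrees at most $s$. Choose a nonzero $q\in\cK[\lambda,z]$ such that $q\pi$ has a polynomial matrix in these degrees. After multiplying $e$ by a nonzero element of $\cK[\lambda,z]$, we may assume that $e$ has polynomial coefficients and that
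\begin{equation}\label{kill}
eq\,(w-\pi w)\in\cI\qquad\text{for every monomial }w\in\cS_k,\ k\le s.
\end{equation}

The image of $X$ in $R\otimes_{K(\lambda,z)}\cF$ is nonzero, since the $E_a$ are linearly independent. This ring is a domain by Lemma \ref{regular}. So for $k\le s$, the matrix of the map $w\mapsto q\pi(X^kw)$, from the span of $\cB_{s-k}$ to that of $\cB_s$, has a nonzero maximal minor in $\cK(\lambda,z)\otimes_{K(\lambda,z)}\cF$. The latter ring is a localization of $\cK\otimes_K\cF$, so it embeds in $\cK(\lambda)((z))$. Hence the minor has finite order at $z=0$.

These data involve finitely many elements of $\cK$. Choose sequences which represent them. The identities above then hold for almost all $t$, and the minors keep their orders. From now on we work with one such large $t$ and omit it from the notation. Implied constants do not depend on $t$. Put
\[
L=\lceil s\ell_t\rceil,\qquad T=\lceil\kappa L/b\rceil,\qquad M=bT.
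\]
The coefficients of $e$, $q$ and $q\pi$ have logarithmic height $O(L)$. We also have
\begin{equation}\label{scale}
H^s=L^{(1+o(1))L},\qquad H^{-\mu}\le L^{-T}.
\end{equation}

\smallskip
\emph{Step 2: the auxiliary form.} Let $X_T$ be obtained from $X$ by deleting from each $F_k$ the terms of degree at least $T$ in $z$. We look for forms $P_0,\dots,P_d$, not all zero, such that
\begin{equation}\label{aux}
q\pi\Big(\sum_{i=0}^dP_iX_T^{bi}\Big)\equiv0\pmod{z^M}
\end{equation}
identically in $\lambda$. Here $P_i$ is a combination of $\cB_{s-bi}$ whose coefficients lie in $\Lambda$ and have degree at most $L$. By \eqref{hilbert}, the number of unknowns in $\mathcal O_K$ is at least
\[
\frac{d\,h(s)\,L^{r+1}}{2\,(r+1)!}.
\]

The left side of \eqref{aux} involves products of at most $\delta bd$ truncated series. Consider a term of degree less than $M$ in such a product, and arrange the degrees of its factors as $n_1\ge n_2\ge\cdots$. Then $n_i\le\min(T,M/i)$. So the polynomial
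\[
D^*=\prod_{i=1}^{\delta bd}D_{\lfloor\min(T,M/i)\rfloor}
\]
carries every such term to an element of $\Lambda$ of size $O(L)$. The degree in $\lambda$ of this element is at most $C_1M\log(3\delta d)+O(1)$.

Multiply \eqref{aux} by $D^*$ and by an integer $e^{O(L)}$, and expand in the standard basis. We get at most
\[
h(s)\cdot2\kappa L\cdot\big(3C_1\kappa L\log(3\delta d)\big)^r
\]
linear equations, whose coefficients lie in $\mathcal O_K$ and have conjugates $e^{O(L)}$. By \eqref{d}, there are at least twice as many unknowns as equations. Siegel's lemma gives a nonzero solution in which all coefficients of the $P_i$ have size $O(L)$.

Let $i_0$ be the least index with $P_{i_0}\ne0$, and put
\[
E=\sum_{i\ge i_0}P_iX_T^{b(i-i_0)},\qquad P^*=eqP_{i_0}.
\]
For large $T$, the minors in Step 1 keep their orders at $z=0$ when $X$ is replaced by $X_T$. So \eqref{aux} and Cramer's rule give
\begin{equation}\label{divide}
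q\pi(E)\equiv0\pmod{z^{M-O(1)}}.
\end{equation}

\smallskip
\emph{Step 3: the auxiliary form vanishes at $z=1$.} Let $0<\eta<1$ be small, and let $j\in\bN^r$ with $|j|\le\eta L$. In this step, $\mathcal E$ denotes any quantity bounded by $L^{C\eta L}$ for large $t$, where $C$ is independent of $\eta$ and $t$. In particular it absorbs factors $e^{O(L)}$. For $\phi=\sum\phi_k(z-1)^k\in\bC[[z-1]]$, put
\[
\|\phi\|=\sum_{k\le\eta L}|\phi_k|.
\]
This seminorm is submultiplicative, and $\|\phi\|\le2\max_{|z|=3}|\phi|$ when $\phi$ is entire.

By \eqref{family}, there is a nonzero $\Omega_j\in K[z]$ of degree $O(1+|j|)$ such that $\Omega_j\mathbf y_j$ is the product of a fixed vector of D-finite power series in $z-1$ and $|j|$ matrices $(\Omega\widetilde B_i)(\zeta+j',z)$. We take for $\Omega_j$ a fixed power of $z-1$ times the product of the corresponding $\Omega(\zeta+j',z)$. The coefficients of a D-finite series satisfy a linear recurrence with polynomial coefficients. Hence the Taylor coefficients at $1$ of $\Omega_j$ and $\Omega_j\mathbf y_j$, up to the order $\eta L$, have conjugates and a common denominator bounded by $\mathcal E$.

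For a form $P$ of degree $k$, write
\[
\langle P\rangle=P(\zeta+j,z,\beta,\Omega_j\mathbf y_j)=\Omega_j^{\delta k}\,[P]_{\beta,j}.
\]
By \eqref{kill},
\begin{equation}\label{identity}
\langle P^*\rangle=\langle e\,q\pi(E)\rangle-\sum_{i>i_0}\langle eqP_i\rangle\,\langle X_T\rangle^{b(i-i_0)}.
\end{equation}

We estimate the terms on the right. By \eqref{Xvalue} and \eqref{scale}, we have $\|\langle X\rangle\|\le\mathcal EL^{-T}$. By (A1), the part deleted from $F_k(\zeta+j;z)$ has seminorm at most $e^{O(L)}/T!\le e^{O(L)}L^{-T}$. Hence
\[
\|\langle X_T\rangle\|\le\mathcal EHL^{-T}.
\]
At $\lambda=\zeta+j$, the coefficients of $q\pi(E)$ are polynomials in $z$, and they are $e^{O(L)}$ on the circle $|z|=L$. By \eqref{divide} and Schwarz's lemma, they are at most $e^{O(L)}L^{-M}$ on $|z|=3$. The form $P^*$ has degree at most $2s$. So for small $\eta$, the identity \eqref{identity} yields
\[
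\|\langle P^*\rangle\|\le\mathcal EH^{2s}L^{-M}\le L^{(3-\kappa)L}.
\]

On the other hand, the Taylor coefficients of $\langle P^*\rangle$ up to the order $\eta L$ lie in $K$. Their conjugates are at most $\mathcal EH^{2s}\le L^{3L}$. The coefficients of $P_{i_0}$ have total degree at most $L$, so these Taylor coefficients have a common denominator at most $\mathcal E\,L!\le L^{2L}$. A nonzero one would therefore be at least $L^{-5[K:\bQ]L}$ in modulus. By the choice of $\kappa$, they all vanish.

Thus $\ord[P^*]_{\beta,j}\ge\eta L-O(1+|j|)$. For a smaller constant $\eta_1>0$, it follows that
\[
\ord[P^*]_{\beta,j}\ge\eta_1L\qquad(j\in\bN^r,\ |j|\le\eta_1L).
\]

\smallskip
\emph{Step 4: conclusion.} The index $i_0$ is the same for almost all $t$. Apply Proposition \ref{vanish} to $P^*$, multiplied by an integer $e^{O(L)}$. It shows that $P^*$ lies in the $K(\lambda,z)$-span of boundedly many forms $w^{(t)}$. These forms have bounded degree in $(\lambda,z)$ and logarithmic height $O(L)=O(\ell_t)$, and they satisfy $[w^{(t)}]_{\beta^{(t)},j}=0$ for all $j$. They therefore define elements $w$ of $\cI\subset\fP$.

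Since $e\notin\fP$, the products of $e$ with the monomials of $\cB_{s-bi_0}$ are linearly independent over $\cK(\lambda,z)$ modulo the span of these elements $w$. This is a statement about the ranks of two matrices. So it also holds over $K(\lambda,z)$ for almost all $t$. As $qP_{i_0}\ne0$, it contradicts the fact that $P^*=eqP_{i_0}$ lies in the span of the $w^{(t)}$.
\end{proof}

\subsection{End of the proofs}

\begin{lemma}\label{indep}
Let $F$ be as in Lemma \ref{basis}.
\begin{itemize}
\item[(1)] The series $F_1(\zeta;z),\dots,F_m(\zeta;z)$, expanded at $z=1$, are linearly independent over $\cD$.
\item[(2)] We have $F(\zeta;z)=Z\omega_0$, where $\omega_0\in\bC^m$ and $Z\in\GL_m(\cD)$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $Y$ be a row over $\cD$ with $YF(\zeta;z)=0$. Apply Proposition \ref{basic} with $p=\delta=N=1$ and $\omega=0$. It shows that $\beta=1$ is degenerate. Here the $E_a$ are the $F_a$. We may take $u=1$, and then the $[w_a]_{1,j}$ are the entries of $Y\Gamma_j$. So $Y\Gamma_j=0$ for some $j$, and $Y=0$.

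(2) Let the columns of $Z$ form a $K$-basis of the solutions of $y'=A(\zeta,z)y$ in $K((z-1))^m$. They are linearly independent over $K((z-1))$, and their entries lie in $\cD$. Applying any $K$-linear form $\bC\to K$ to the Taylor coefficients of $F(\zeta;z)$ at $1$ gives such a solution. So these coefficients span a finite-dimensional $K$-space, and $F(\zeta;z)=Z\omega_0$ for a constant vector $\omega_0$.

If $Z$ had fewer than $m$ columns, its minors would give a nonzero row $Y$ over $\cD$ with $YZ=0$. This contradicts (1). So $Z$ is invertible. The matrix $Z^{-1}$ satisfies the adjoint system, and hence its entries lie in $\cD$.
\end{proof}

Now let $f_1,\dots,f_n\in\cH$. By Lemma \ref{deform}, we have $f_i=G_i(\zeta;z)$ with $G_i$ admissible. Choose $F$ by Lemma \ref{basis}. By Lemma \ref{spec}, the series $f_i,F_1(\zeta;z),\dots,F_m(\zeta;z)$ are linearly dependent over $K(z)$, and the same holds with $1$ in place of $f_i$. Lemma \ref{indep}(1) then gives
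\begin{equation}\label{span}
1,f_1,\dots,f_n\in\sum_{k=1}^mK(z)\,F_k(\zeta;z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Substitute $F(\zeta;z)=Z\omega_0$ in \eqref{span} and take constant terms at $z=1$. This shows that $1,\xi_1,\dots,\xi_n$ are $K$-linear combinations of the coordinates of $\omega_0=Z^{-1}F(\zeta;z)$. So there is a matrix $Y$ over $\cD$ with
\[
YF(\zeta;z)={}^T(1,\xi_1,\dots,\xi_n).
\]
The monomials of degree $\delta$ in this vector are the monomials of degree at most $\delta$ in $\xi$. Recall that every $\beta$ with $\theta(\beta)\ne0$ is nondegenerate.

Apply Proposition \ref{basic} to the monomials of $Q$. For a given $\delta$ there are only finitely many possible sets of monomials. This proves the inequality with $N$ equal to the number of monomials of $Q$.

Next, the monomials of degree at most $\delta$ in $\xi$ span a $\bQ$-space of dimension $O(\delta^\tau)$. Choose a basis of this space among them. Then $aQ(\xi)=\theta(\beta)$ for an integer vector $\beta$ with $\max|\beta_\nu|\le a'H$, where the positive integers $a$ and $a'$ depend only on $\xi$ and $\delta$. Proposition \ref{basic} now gives the inequality with $N=\delta^\tau$.
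\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Replacing $z$ by $\alpha z$, we may assume that $\alpha=1$. The monomials of a given degree in the $f_i$ lie in $\cH$ and satisfy a system with no pole at $1$. So we may also assume that $Q$ is linear. Write the relation as $\beta f(1)=0$, and take $K$ large enough to contain the entries of $\beta$ and the coefficients of $A_0$.

Let $\mathbf b\in K[[z-1]]^n$ be the row vector with $\mathbf b'=-\mathbf bA_0$ and $\mathbf b(1)=\beta$. Then $\mathbf bf$ is constant, and so it is zero. By \eqref{span}, we have $f=UF(\zeta;z)$ for a matrix $U$ over $K(z)$. Lemma \ref{indep}(1) gives $\mathbf bU=0$.

The left kernel of $U$ in $K[z]^n$ is a direct summand. So $\mathbf b$ is a $K[[z-1]]$-linear combination of its elements. Setting $z=1$, we find an element $\mathbf p$ of this kernel with $\mathbf p(1)=\beta$. The relation $\mathbf p(z)f(z)=0$ is the required one.
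\end{proof}

\begin{thebibliography}{AF3}
\bibitem[AP]{AP} S. A. Abramov and M. Petkov\v sek, \emph{On the structure of multivariate hypergeometric terms}, Adv. in Appl. Math. 29 (2002), 386--411.
\bibitem[AF1]{AF1} B. Adamczewski and C. Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris 361 (2023), 1011--1028.
\bibitem[AF2]{AF2} B. Adamczewski and C. Faverjon, \emph{Algebraic independence measures for the values of $E$-functions and $M$-functions}, preprint, 2025.
\bibitem[AF3]{AF3} B. Adamczewski and C. Faverjon, \emph{The Siegel--Shidlovskii method revisited}, arXiv:2611.02907.
\bibitem[An]{An} Y. Andr\'e, \emph{S\'eries Gevrey de type arithm\'etique I, II}, Ann. of Math. 151 (2000), 705--740 and 741--756.
\bibitem[Be]{Be} F. Beukers, \emph{A refined version of the Siegel--Shidlovskii theorem}, Ann. of Math. 163 (2006), 369--379.
\bibitem[Ca]{Ca} J. Canny, \emph{Generalised characteristic polynomials}, J. Symbolic Comput. 9 (1990), 241--250.
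\bibitem[Ch]{Ch} G. V. Chudnovsky, \emph{On some applications of diophantine approximations}, Proc. Nat. Acad. Sci. U.S.A. 81 (1984), 1926--1930.
\bibitem[FN]{FN} N. I. Fel'dman and Yu. V. Nesterenko, \emph{Transcendental Numbers}, Encyclopaedia Math. Sci. 44, Springer, 1998.
\bibitem[FR]{FR} S. Fischler and T. Rivoal, \emph{Values of $E$-functions are not Liouville numbers}, J. \'Ec. polytech. Math. 11 (2024), 1--18.
\bibitem[G1]{G1} A. I. Galochkin, \emph{Arithmetic properties of the values of certain entire hypergeometric functions}, Siberian Math. J. 17 (1976), 894--906.
\bibitem[G2]{G2} A. I. Galochkin, \emph{Criterion for membership of hypergeometric Siegel functions in a class of $E$-functions}, Math. Notes 29 (1981), 3--8.
\bibitem[La]{La} S. Lang, \emph{A transcendence measure for $E$-functions}, Mathematika 9 (1962), 157--161.
\bibitem[Li]{Li} L. Lipshitz, \emph{The diagonal of a $D$-finite power series is $D$-finite}, J. Algebra 113 (1988), 373--378.
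\bibitem[MW]{MW} D. W. Masser and G. W\"ustholz, \emph{Zero estimates on group varieties I}, Invent. Math. 64 (1981), 489--516.
\bibitem[Os]{Os} C. F. Osgood, \emph{Some theorems on diophantine approximation}, Trans. Amer. Math. Soc. 123 (1966), 64--87.
\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.
\bibitem[Sh]{Sh} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter Stud. Math. 12, de Gruyter, 1989.
\bibitem[Si]{Si} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no. 1.
\bibitem[Vo]{Vo} P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. 118 (1996), 989--996.
\bibitem[WZ]{WZ} H. S. Wilf and D. Zeilberger, \emph{An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities}, Invent. Math. 108 (1992), 575--633.
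\end{thebibliography}

\end{document}
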